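\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Remark}[Thm]{Remark}
\newcommand{\bR}{\mathbb R}
\newcommand{\bT}{\mathbb T}
\newcommand{\mR}{\mathcal R}
\newcommand{\mD}{\mathcal D}
\newcommand{\ep}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\one}{\mathbf 1}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Pf}{\noindent{\it Proof:}\ }
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}

\title{Existence of weak solutions of the compressible Navier--Stokes
equations with adiabatic exponent below $3/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:} Let $\Omega$ be a smooth bounded domain in $\bR^3$.
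The barotropic Navier--Stokes equations with constant viscosities are
considered in $\Omega$, the main example of a pressure being $a\rho^\gamma$.
Weak solutions are shown to exist, for all data of finite energy and on every
time interval, when $\gamma>27/22$. The theory of Lions and Feireisl requires
$\gamma>3/2$, and so leaves out air, for which $\gamma=7/5$. A test function
built from a Monge--Amp\`ere equation gives a gain of integrability for the
pressure, for every pressure law and in every dimension. An iteration over
nested balls turns this into a local $L\log^kL$ bound on $\rho^{3/2}$.
Compactness is then obtained from the duality between $L\log^kL$ and an
exponential class.

\section{Introduction}

Let $\Omega\subset\bR^3$ be a smooth bounded domain, let $0<T<\infty$, and set
$Q=(0,T)\times\Omega$. We look for a density $\rho\ge0$ and a velocity $u$
satisfying
\begin{equation}\label{NS}
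\partial_t\rho+\dv(\rho u)=0,\qquad
\partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla\pi=\dv S
\end{equation}
in $Q$, with $u=0$ on $\partial\Omega$ and
\begin{equation}\label{const}
\pi=p(\rho),\qquad S=S(u)=\mu(\nabla u+\nabla u^T)+\lambda(\dv u)I .
\end{equation}
The viscosities are constants with $\mu>0$ and $2\mu+3\lambda\ge0$. The
function $p$ is positive and $C^2$ on $(0,\infty)$, $p(0)=0$, and for some
constants $\gamma,\gamma_1$,
\begin{equation}\label{P}
1<\gamma\le sp'(s)/p(s)\le\gamma_1,\qquad s>0 .
\end{equation}
The main example is $p(s)=as^\gamma$. For this law Lions \cite{L} constructed
weak solutions with large data when $\gamma\ge9/5$, and Feireisl, Novotn\'y and
Petzeltov\'a \cite{FNP} did so when $\gamma>3/2$. For $\gamma\le3/2$ the usual
estimates do not prevent the pressure or the kinetic energy from concentrating,
and existence is a well-known open problem. This range contains the exponents
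$7/5$ of a diatomic gas and $4/3$ of a polyatomic gas. Jiang and Zhang
\cite{JZ1}, \cite{JZ2} treated all $\gamma>1$ under symmetry assumptions,
Plotnikov and Weigant \cite{PW} treated the planar isothermal case, and Hu
\cite{H} estimated the size of the possible concentration set. For recent large
data results in the plane, with a bulk viscosity that grows with the density,
see \cite{FJLL}, \cite{FHL}. As far as we know, the condition $\gamma>3/2$ has
not been lowered for general data in three dimensions. Here we lower it to
$\gamma>27/22=1.227\ldots$.

Our treatment of the borderline pressure laws in \eqref{G} below follows the
paper of Edward, Hudson and Leckband \cite{EHL} on
equations of $n$-Laplace type. They show that a gain of a logarithm can do the
work of a gain of a power: a coefficient in $L\log^mL$ is paired with an
exponentially integrable function, and a self-improving inequality is iterated
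over nested balls. For us the coefficient is $\rho^{3/2}$, and the exponentially
integrable function is a Riesz transform of the truncated density. (Orlicz
spaces were used for planar flows by Erban \cite{E}.) In \cite{EHL} the
improvement at each step is supplied by the Moser--Trudinger inequality. Here
it is supplied by Theorem \ref{tail1}, which is the main new ingredient.

We write $V\in L\log^kL(K)$ if $\int_K|V|\log^k(e+|V|)<\infty$. Our growth
condition is
\begin{equation}\label{G}
p(s)\ge c_0\,s^{27/22}\log^m s\quad\mbox{for }s\ge2,\qquad
\mbox{with }c_0>0\mbox{ and }m>4 .
\end{equation}
It holds for $as^\gamma$ whenever $\gamma>27/22$. The letters $C$ and $c$ stand
for large and small positive constants which may change from line to line.

The first theorem does not use \eqref{const}. A version with an explicit
constant is given in Theorem \ref{tail}.

\begin{Thm}\label{tail1}
Let $d\ge1$, let $O\subset\bR^{1+d}$ be bounded and open, and let $K\subset O$
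be compact. Suppose $\rho\ge0$, $\pi\ge0$, $u$ and $S$ satisfy \eqref{NS} in
$\mD'(O)$, and that for some $N\ge1$,
\begin{equation}\label{N}
\int_O(\rho+\rho|u|^2+\pi)\,dx\,dt+\|S\|_{L^2(O)}\le N .
\end{equation}
If $1\le q\le2$ and $\rho\in L^q(O)$, then for all $R>0$,
\begin{equation}\label{taileq}
\int_{K\cap\{\rho>R\}}\pi\,dx\,dt\le
C\Big(\frac{1+\|\rho\|_{L^q(O)}}{R}\Big)^{q/(dq+1)},
\end{equation}
where $C$ depends only on $d,K,O$ and $N$.
\end{Thm}

For $S=0$, Serre \cite{S} bounded the integral of $\rho^{1/d}\pi$ by testing
against a solution of a Monge--Amp\`ere equation in space and time. We start
from his idea. The Hessian of his test function is controlled only in $L^1$, so
it cannot be paired with a viscous stress in $L^2$. We construct a test function
whose spatial Hessian is bounded in $L^2$.

\begin{Thm}\label{dens}
In Theorem \ref{tail1} let $d=3$. Suppose that $\rho\in L^2(O)$ and
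$\pi\ge p(\rho)$, where $p$ satisfies \eqref{G}. If $0\le k<m-1$, then
\[
\int_K\rho^{3/2}\log^k(e+\rho)\,dx\,dt\le C .
\]
The constant depends only on $K,O,N,c_0,m,k$, and not on $\|\rho\|_{L^2(O)}$.
\end{Thm}

\begin{Remark}\label{sharp}
If $\|S\|_{L^2}$ is replaced by $\|S\|_{L^1}$ in \eqref{N}, there is no uniform
decay in \eqref{taileq} for $q=1$. When $d=q=1$, the exponent $1/2$ in
\eqref{taileq} cannot be increased.
\end{Remark}

Set $P(s)=s\int_0^sp(y)y^{-2}dy$. The energy of an initial density
$\rho_0\ge0$ and an initial momentum $J_0$, with $J_0=0$ where $\rho_0=0$, is
\[
E_0=\int_\Omega\Big(\frac{|J_0|^2}{2\rho_0}+P(\rho_0)\Big)dx .
\]
Our main result is the following. Finite energy weak solutions are defined, in
the usual way, in Section 2.

\begin{Thm}\label{main}
Assume \eqref{P} and \eqref{G}. For all data $(\rho_0,J_0)$ with $E_0<\infty$
and every $T$, the system \eqref{NS}, \eqref{const} has a finite energy weak
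solution in $Q$. In particular, this holds for $p(\rho)=a\rho^\gamma$ with any
$\gamma>27/22$.
\end{Thm}

We do not settle the range $1<\gamma\le27/22$ for the power law. Theorem
\ref{compact} reduces it to a single estimate on the density, and we comment on
this after its proof.

Section 2 collects facts about Orlicz spaces and the results we quote, and
verifies Remark \ref{sharp}. Theorems \ref{tail1}, \ref{dens} and \ref{main} are
proved in Sections 3, 4 and 5 respectively. The proofs of two technical lemmas
are left to an appendix.

\section{Preliminaries}

\subsection{Orlicz spaces and weak convergence}

We abbreviate $L^r(0,T;L^s)$ to $L^rL^s$, and similarly for Sobolev spaces. The
weakly continuous maps from $[0,T]$ to $L^s(\Omega)$ form the space $C_wL^s$.
Functions on $\Omega$ are extended by zero to $\bR^3$.

Let $\Delta^{-1}$ be convolution with the Newtonian kernel of $\bR^3$, and let
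$\mR$ be the matrix of operators $\partial_i\partial_j\Delta^{-1}$. Thus $\mR B$
is a matrix if $B$ is a scalar, $\mR W=\nabla\Delta^{-1}\dv W$ if $W$ is a
vector, and $\mR:F$ is a scalar if $F$ is a matrix. These operators are bounded
on $L^s(\bR^3)$ for $1<s<\infty$, with norm at most $Cs$ for $s\ge2$. Summing
the exponential series, we find $\alpha_0>0$ such that
\begin{equation}\label{exp}
\int_Q\exp(\alpha_0|\mR B|)\le C\qquad
\mbox{if $|B|\le1$ and $B$ vanishes outside $Q$.}
\end{equation}
The Orlicz--H\"older inequality will be used in the following form.

\begin{Lemma}\label{orlicz}
Let $k>3$, let $K\subset Q$ be compact, and let $B$ be as in \eqref{exp}.
Suppose $\rho\ge0$, $\int_K\rho^{3/2}\log^k(e+\rho)\le Y$ and
$\|w\|_{L^\infty L^2}\le Y$. Then for $R\ge e$,
\[
\big\|\sqrt\rho\,w\,(1+|\mR B|)\one_{K\cap\{\rho>R\}}\big\|_{L^2L^{6/5}}
\le C(Y)(\log R)^{1-k/3}.
\]
\end{Lemma}

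\Pf For $s\ge e$ and $y\ge0$ we have the Young inequality
\[
s^{3/2}(1+y)^3\le Cs^{3/2}\log^3s+Cs^{-1/2}e^{\alpha_0y},
\]
because either $\alpha_0y\le4\log s$ or $s^2<e^{\alpha_0y/2}$. With \eqref{exp}
this gives
\[
\int_{K\cap\{\rho>R\}}\rho^{3/2}(1+|\mR B|)^3\le CY(\log R)^{3-k}+CR^{-1/2}.
\]
Now use H\"older's inequality in $x$, with $5/6=1/2+1/3$, and then in $t$. \qed

\begin{Lemma}\label{product}
Let $r>1$. Suppose $h_j$ is bounded in $L^\infty L^r(\Omega)$, and
$h_j(t)\wto h(t)$ in $L^r$ for almost every $t$. Suppose that for each
$\kappa>0$ there is a splitting
\begin{equation}\label{split}
h_j=h_j'+h_j'',\qquad \sup_j\|h_j'\|_{L^2L^{3/2}}<\infty,\qquad
\sup_j\|h_j''\|_{L^2L^{6/5}}\le\kappa .
\end{equation}
If $v_j\wto v$ in $L^2H^1(\bR^3)$, then $\int_Qh_jv_j\to\int_Qhv$.
\end{Lemma}

This is proved in the Appendix.

\subsection{Weak solutions, and two quoted lemmas}

By \eqref{P}, $P$ is convex and increasing,
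$p/(\gamma_1-1)\le P\le p/(\gamma-1)$, and $p(s)\ge p(1)s^\gamma$ for $s\ge1$.
We call $(\rho,u)$ {\it renormalized} if
\begin{equation}\label{ren}
\partial_tb(\rho)+\dv(b(\rho)u)+(\rho b'(\rho)-b(\rho))\dv u=0
\quad\mbox{in }\mD'((0,T)\times\bR^3)
\end{equation}
for each $b\in C^1[0,\infty)$ whose derivative is eventually constant. A {\it
finite energy weak solution} is a renormalized pair with the following
properties.

\smallskip
i) $0\le\rho\in C_wL^\gamma$, $u\in L^2H_0^1(\Omega)$, and $\rho u$ has a
representative in $C_wL^{2\gamma/(\gamma+1)}$. The values of $\rho$ and $\rho u$
at $t=0$ are $\rho_0$ and $J_0$.

ii) Equations \eqref{NS}, \eqref{const} hold in $\mD'(Q)$.

iii) For almost every $t$,
\begin{equation}\label{energy}
\int_\Omega\big(\tfrac12\rho|u|^2+P(\rho)\big)(t)\,dx
+\int_0^t\!\!\int_\Omega\big(\mu|\nabla u|^2+(\mu+\lambda)(\dv u)^2\big)\le E_0 .
\end{equation}

\begin{Lemma}\label{known}
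{\rm(See \cite{DL}, \cite{L}, \cite{FNP}, \cite{F}, and \cite{NS}, Chapters 6
and 7.)}

A) If $f_j\wto f$ in $L^{r_1}(\bR^3)$ and $g_j\wto g$ in $L^{r_2}(\bR^3)$, where
$r_1,r_2<\infty$ and $1/r_1+1/r_2=1/r<1$, then
$f_j\mR g_j-g_j\mR f_j\wto f\mR g-g\mR f$ in $L^r$.

B) Let $u\in L^2H_0^1$, $0\le\beta\in L^\infty(Q)$ and $g\in L^1(Q)$. If
$\partial_t\beta+\dv(\beta u)=g$ in $\mD'((0,T)\times\bR^3)$, then $\beta$
satisfies \eqref{ren} with right side $b'(\beta)g$. If $\rho\in C_wL^\gamma$ and
$(\rho,u)$ is renormalized, then $\rho\in C([0,T];L^1)$.

C) Suppose $p$ satisfies \eqref{P}, and $s^{1-\Gamma}p'(s)$ has a positive
finite limit at infinity for some $\Gamma\ge4$. Then a finite energy weak
solution exists for all data with $E_0<\infty$.
\end{Lemma}

The second lemma is the standard theory of the periodic Monge--Amp\`ere
equation. For existence and uniqueness see \cite{Li}, \cite{CE}; the estimates
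are those of Caffarelli \cite{C1}, \cite{C2}. We write $\av g$ for the mean of
$g$ over a torus.

\begin{Lemma}\label{MA}
Let $\bT$ be a flat torus and $\Lambda>1$. There are $\alpha\in(0,1)$ and $C_0$,
depending only on $\bT$ and $\Lambda$, with the following property. If
$g\in C^\alpha(\bT)$, $\Lambda^{-1}\le g\le\Lambda$ and $\av g=1$, then exactly
one $v\in C^2(\bT)$ satisfies
\[
I+D^2v>0,\qquad\det(I+D^2v)=g,\qquad\av v=0 .
\]
Moreover $\|v\|_{C^{1,\alpha}}\le C_0$, and $\|v\|_{C^{2,\alpha}}$ is bounded in
terms of $\bT$, $\Lambda$ and $\|g\|_{C^\alpha}$.
\end{Lemma}

\subsection{Proof of Remark \ref{sharp}}

Let $O=(-1,1)^{1+d}$, $K=[-\frac12,\frac12]^{1+d}$, $R>2$ and
$F=\{|x_1|<1/R\}$. Take $u=0$, $\rho=2R\one_F$ and $S=\pi I$. Then \eqref{NS}
holds for any $\pi$, and $\|\rho\|_{L^1}\le C$. If $\pi=R\one_F$, then
$\|S\|_{L^1}\le C$ and the left side of \eqref{taileq} equals $2$. If
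$\pi=R^{1/2}\one_F$, then $\|S\|_{L^2}\le C$ and the left side equals
$2R^{-1/2}$. \qed

\section{Bound on the pressure}

In this section $n=d+1$ and $z=(t,x)\in\bR^n$. The symbols $\nabla$, $D^2$,
$\Delta$ refer to all $n$ variables, and $\nabla_x$, $D_x^2$ to the space
variables. Let $\Pi$ be the orthogonal projection of $\bR^n$ onto the space
directions, and write $M[\xi]=\xi\cdot M\xi$. Unless stated otherwise, constants
depend only on $d$. Theorem \ref{tail1} follows from the next result by covering
$K$ with finitely many small balls.

\begin{Thm}\label{tail}
Under the hypotheses of Theorem \ref{tail1}, suppose $O$ lies in a unit cube
with sides parallel to the axes. Let $\chi\in C_c^\infty(O)$ satisfy
$0\le\chi\le1$, $\chi=1$ on $K$, and $\|\chi\|_{C^2}\le L$, where $L\ge1$. Set
$X=1+\|\rho\|_{L^q(O)}$. Then
\[
\int_{K\cap\{\rho>R\}}\pi\le C(LN)^{1+1/d}(X/R)^{q/(dq+1)} .
\]
\end{Thm}

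\subsection{The test function}

\begin{Lemma}\label{test}
Let $0<\ep\le1/(4n)$, $1\le\tau\le\ep^{-1/2}$, and
$\bT=(\bR/\tau\mathbb Z)\times(\bR/\mathbb Z)^d$. Let $f\in C^\infty(\bT)$
satisfy $f\ge0$ and $\av f\le\ep$. Then there are $\phi\in C^2(\bT)$ and
$w\in C(\bT)$ such that:

A) $|\phi|+|\nabla\phi|\le C$, $\ 0\le w\le2$, and $D^2\phi\ge-wI$.

B) $\av{w^2+|\nabla\phi|^2}\le C\ep$ and $\av{|D_x^2\phi|^2}\le C$.

C) At each point, the matrix $H=D^2\phi+2I\ge0$ satisfies
\[
\tr(\Pi H)\ge\frac1{4\ep}\qquad\mbox{or}\qquad\det H\ge2^{-n-1}f .
\]
\end{Lemma}

\Pf We solve a Monge--Amp\`ere equation, and then cap the spatial Hessian of the
solution by an infimal convolution in $x$. The convolution moves points, so the
displacement is built into the equation in advance.

\medskip\noindent{\bf Step 1: the equation.}
We claim that some $v\in C^2(\bT)$, with $I+D^2v>0$, satisfies
\begin{equation}\label{fixed}
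\det(I+D^2v)=\frac{1+f\circ\Xi}{\av{1+f\circ\Xi}},\qquad
\mbox{where }\ \Xi(z)=z+\ep\Pi\nabla v(z).
\end{equation}
Take $\alpha$ and $C_0$ from Lemma \ref{MA}, with $\Lambda=2+\max f$. The set
$\mathcal K=\{\|v\|_{C^{1,\alpha}}\le C_0\}$ is convex and compact in
$C^1(\bT)$. Given $v_0\in\mathcal K$, let $g$ be the right side of \eqref{fixed}
formed with $v_0$. It has mean $1$, lies between $\Lambda^{-1}$ and $\Lambda$,
and is bounded in $C^\alpha$ uniformly in $v_0$. Lemma \ref{MA} gives a solution
$v\in\mathcal K$. The map $v_0\mapsto v$ is continuous in $C^1$, by the
$C^{2,\alpha}$ bound and uniqueness. Schauder's theorem gives a fixed point. The
numbers $\alpha$ and $C_0$ play no further role.

For fixed $t$, the map $y\mapsto y+\ep\nabla_xv(t,y)$ is the gradient of a
uniformly convex function, and it commutes with integer translations. So $\Xi$
is a $C^1$ diffeomorphism of $\bT$. Its Jacobian is at least
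$(1-\ep)^d\ge1/2$, and hence $\av{f\circ\Xi}\le2\ep$. With $V=D^2v$ and $M=I+V$,
we obtain
\begin{equation}\label{det}
\det M\ge\frac{1+f\circ\Xi}{1+2\ep}.
\end{equation}

\noindent{\bf Step 2: the infimal convolution.}
Define
\[
\phi(t,x)=\min_{y\in\bR^d}\Big(v(t,y)+\frac{|x-y|^2}{2\ep}\Big)+\mbox{const},
\]
where the constant is chosen so that $\av\phi=0$. The minimum is attained only
where $\Xi(t,y)=(t,x)$, and $\nabla\phi\circ\Xi=\nabla v$. Thus
$\phi\in C^2(\bT)$ and $D^2\phi\circ\Xi=V(I+\ep\Pi V)^{-1}$. From now on $V$ and
$M$ are evaluated at $z$, and $D^2\phi$, $H$, $f$ and $w$ at $\Xi(z)$. We have
\begin{equation}\label{hess}
D^2\phi[\xi]=\min_{\eta\in\Pi\bR^n}\big(V[\xi-\eta]+\ep^{-1}|\eta|^2\big).
\end{equation}
Indeed, the expression is strictly convex in $\eta$. Its critical point is
$\eta=\ep\Pi V\xi'$, where $\xi'=\xi-\eta=(I+\ep\Pi V)^{-1}\xi$, and its value
there is $\xi\cdot V\xi'$.

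\medskip\noindent{\bf Step 3: proof of C.}
Since $V[\xi-\eta]\ge M[\xi-\eta]-2|\xi|^2-2|\eta|^2$ and $\ep\le1/4$, formula
\eqref{hess} gives
\[
H[\xi]\ge\min_{\eta\in\Pi\bR^n}\Big(M[\xi-\eta]+\frac{|\eta|^2}{2\ep}\Big)
=H_0[\xi],\qquad H_0=(M^{-1}+2\ep\Pi)^{-1}>0 .
\]
Suppose $\tr(\Pi H)<1/(4\ep)$. Then the nonnegative matrix
$H_0^{1/2}\Pi H_0^{1/2}$ has trace less than $1/(4\ep)$, so
$2\ep\Pi\le\frac12H_0^{-1}$. Therefore $M^{-1}\ge\frac12H_0^{-1}$, and
$H\ge H_0\ge\frac12M$. By \eqref{det}, $\det H\ge2^{-n-1}f$.

\medskip\noindent{\bf Step 4: proof of A and B.}
Let $-1<\kappa_1\le\dots\le\kappa_n$ be the eigenvalues of $V$, and let
$h(\kappa)=\kappa/(1+\ep\kappa)$. If $\eta$ ranges over all of $\bR^n$ in
\eqref{hess}, the minimum becomes $h(V)[\xi]$. So $D^2\phi\ge h(V)$. Let $w$ be
the negative part of $h(\kappa_1)$. Then $D^2\phi\ge-wI$ and
$w\le2\kappa_1^-\le2$. We claim that
\begin{equation}\label{lap}
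\Delta\phi\ge w^2/8-C\ep .
\end{equation}
If $\kappa_n\ge4n$, then $h(\kappa_n)\ge2n$, so
$\Delta\phi\ge2n-2(n-1)=2$. If $\kappa_n<4n$, then
$h(\kappa_i)\ge\kappa_i-C\ep$ for all $i$. In this case we use \eqref{det} and
the inequality $\kappa\ge\log(1+\kappa)+(\kappa^-)^2/2$ to get
\[
\sum\kappa_i\ge\log\det M+(\kappa_1^-)^2/2\ge-2\ep+w^2/8 .
\]
This proves \eqref{lap}. Since $\av{\Delta\phi}=0$, it follows that
\begin{equation}\label{L1}
\av{w^2}+\av{|\Delta\phi|}\le C\ep .
\end{equation}

Taking $\eta=\xi\in\Pi\bR^n$ in \eqref{hess} shows that
$D_x^2\phi\le\ep^{-1}I$. Also $D^2\phi\ge-2I$ implies
$|D^2\phi|\le C(1+|\Delta\phi|)$. Hence
$|D_x^2\phi|^2\le C(1+\ep^{-1}|\Delta\phi|)$, and \eqref{L1} gives
$\av{|D_x^2\phi|^2}\le C$.

Because $\phi$ has period $1$ in each $x_i$ and $D^2\phi\ge-2I$, we have
$|\nabla_x\phi|\le C$. The spatial mean $a(t)$ of $\phi$ has period $\tau$ and
mean zero, and $a''\ge-C\ep$ by \eqref{lap}. So $|a|\le C\ep\tau^2\le C$, and
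$|\phi|\le C$. The inequalities
$\phi(t\pm1,x)\ge\phi(t,x)\pm\partial_t\phi(t,x)-1$ then give
$|\partial_t\phi|\le C$. Finally,
$\av{|\nabla\phi|^2}=-\av{\phi\Delta\phi}\le C\ep$ by \eqref{L1}. \qed

\subsection{Proof of Theorem \ref{tail}}

We may assume $O\subset(0,1)^n$. Set
\[
F=K\cap\{\rho>R\},\qquad \mathcal I=\int_F\pi,\qquad
\ep=(X/R)^{q/(dq+1)},\qquad \tau^2=\max\{1,\ \ep^{1/q-1}/X\}.
\]
Since $\mathcal I\le N$, we may also assume that $\ep\le1/(4n)$ and
$\mathcal I>0$. Then $\tau^2\le1/\ep$, and
\begin{equation}\label{choice}
|F|\le(X/R)^q\le\ep,\qquad \tau^2R\ep\ge\ep^{1/q}R/X=\ep^{-d}.
\end{equation}
Let $f,\phi,w,H$ be as in Lemma \ref{test}. Below, these functions and the
derivatives of $\phi$ are evaluated at $(\tau t,x)$. Thus the integral over $O$
of any nonnegative one is at most its mean over $\bT$.

Let $\zeta(t,x)=\chi(t,x)\phi(\tau t,x)\in C_c^2(O)$. Test the first equation in
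\eqref{NS} with $\partial_t\zeta$ and the second with $\nabla_x\zeta$. This is
allowed because all the fluxes are integrable. Adding,
\begin{equation}\label{virial}
\int_O\big(\rho\,(1,u)\otimes(1,u)+\pi\Pi\big):D^2\zeta
=\int_OS:D_x^2\zeta\le CLN,
\end{equation}
where we used parts A and B of the lemma. On the left, the terms in which both
derivatives fall on $\phi$ add up to $\chi\,A:D^2\phi$, with
\[
A=\rho\,(\tau,u)\otimes(\tau,u)+\pi\Pi\ \ge\ \pi\Pi,\qquad
\det A=\tau^2\rho\pi^d .
\]
The other terms are bounded in absolute value by
$CL(\rho+\rho|u|^2+\pi+\tau^2\rho|\nabla\phi|^2)$. Moreover,
\[
\chi\,A:D^2\phi\ge\one_F\,A:H-(w+2\one_F)\tr A,\qquad
\tr A=\tau^2\rho+\rho|u|^2+d\pi .
\]
So \eqref{virial} gives
\[
\int_FA:H\le CL\Big(N+\tau^2\int_O\rho g\Big),\qquad g=w+|\nabla\phi|+\one_F .
\]
We have $0\le g\le C$, and $\int_Og^2\le C\ep$ by part B and \eqref{choice}. If
$\tau=1$, then $\tau^2\int\rho g\le CN$. If $\tau>1$, we use H\"older's
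inequality. The exponent conjugate to $q$ is at least $2$, so
$\tau^2\int\rho g\le C\tau^2X\ep^{1-1/q}=C$. In both cases $\int_FA:H\le CLN$.

Now $A:H\ge\pi\tr(\Pi H)$, and the inequality of arithmetic and geometric means
gives $A:H\ge n(\det A\,\det H)^{1/n}$. By part C of the lemma,
\begin{equation}\label{min}
\int_F\min\big\{\pi/\ep,\ (\tau^2R\,\pi^df)^{1/n}\big\}\le CLN .
\end{equation}
The function $\phi$ no longer appears. By mollification and Fatou's lemma,
\eqref{min} holds for every integrable $f\ge0$ with $\av f\le\ep$. Choose
$f(\tau t,x)=\ep\mathcal I^{-1}(\pi\one_F)(t,x)$. Then \eqref{choice} and
\eqref{min} give
\[
\min\big\{\mathcal I/\ep,\ (\mathcal I/\ep)^{d/n}\big\}\le CLN ,
\]
and so $\mathcal I\le C(LN)^{n/d}\ep$. \qed

\section{$L\log^kL$ bound on the density}

{\it Proof of Theorem \ref{dens}:} Fix a point of $K$, and let $B_h\subset\bR^4$
be the ball of radius $h$ about it. Choose $r\le1/4$ so that $B_{2r}\subset O$.
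Set
\[
Y(h)=1+\int_{B_h}\rho^{3/2}\log^k(e+\rho).
\]
It is enough to bound $Y(r)$. Note that $Y(2r)<\infty$, since $\rho\in L^2(O)$.

Let $r\le h'<h\le2r$. We apply Theorem \ref{tail} on $B_h$, with $d=3$, $q=3/2$,
$L\le C(h-h')^{-2}$ and $X\le2Y(h)^{2/3}$. The exponent $q/(dq+1)$ is $3/11$, so
\[
\int_{B_{h'}\cap\{\rho>2^i\}}\pi\le C(h-h')^{-8/3}\,Y(h)^{2/11}\,2^{-3i/11},
\qquad i\ge1 .
\]
Since $3/2=27/22+3/11$, condition \eqref{G} gives
\[
\rho^{3/2}\log^k(e+\rho)\le C\,2^{3i/11}\,i^{k-m}\,\pi\qquad
\mbox{where }2^i<\rho\le2^{i+1}.
\]
The series $\sum i^{k-m}$ converges, and therefore
\begin{equation}\label{self}
Y(h')\le C(h-h')^{-8/3}\,Y(h)^{2/11}.
\end{equation}
Let $h_i=2r-2^{-i}r$. By \eqref{self},
$Y(h_i)\le C_1^{i+1}Y(h_{i+1})^{2/11}$, where $C_1\ge1$ depends only on
$r,N,c_0,m,k$. After $j$ steps,
\[
Y(r)\le C_1^{\sum_{i\ge0}(i+1)(2/11)^i}\;Y(2r)^{(2/11)^j}.
\]
The last factor tends to $1$ as $j\to\infty$. \qed

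\section{Existence}

Let $\Gamma=\gamma_1+3$. We deduce Theorem \ref{main} from a compactness theorem
which holds for every $\gamma>1$.

\begin{Thm}\label{compact}
Assume \eqref{P} and $E_0<\infty$, and let $0\le\delta_j\to0$. Let
$(\rho_j,u_j)$ be finite energy weak solutions for the pressure laws
$p_j(s)=p(s)+\delta_js^\Gamma$. Suppose their data converge to $(\rho_0,J_0)$ in
$L^1(\Omega)$, and their initial energies are at most $E_0+o(1)$. Suppose that
for some $k>3$ and every compact $K\subset Q$,
\begin{equation}\label{hyp}
\sup_j\int_K\rho_j^{3/2}\log^k(e+\rho_j)<\infty .
\end{equation}
Then, along a subsequence, $\rho_j\to\rho$ in $L^1(Q)$ and $u_j\wto u$ in
$L^2H_0^1$, where $(\rho,u)$ is a finite energy weak solution for the law $p$
and the data $(\rho_0,J_0)$.
\end{Thm}

\noindent{\it Proof of Theorem \ref{main}:} Take $\delta_j=j^{-\Gamma-1}$,
$\rho_{0,j}=\min(\rho_0,j)$ and $J_{0,j}=J_0\rho_{0,j}/\rho_0$. These data
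converge in $L^1$, and their energies for the laws $p_j$ are at most
$E_0+|\Omega|/j$. Lemma \ref{known} part C gives solutions $(\rho_j,u_j)$, with
$\rho_j\in L^\infty L^\Gamma\subset L^2(Q)$. By \eqref{energy}, they satisfy
\eqref{N} with $O=Q$ and $N$ independent of $j$. Since $m>4$, Theorem \ref{dens}
gives \eqref{hyp} for some $k>3$, and Theorem \ref{compact} applies. \qed

The proof of Theorem \ref{compact} follows the effective viscous flux method of
Lions \cite{L}, with Feireisl's control of oscillations as in \cite{FNP}. Those
works use $\gamma>3/2$ at several points, so we give the whole argument. We pass
to subsequences without comment.

\subsection{The pressure and the convective term}

By \eqref{energy}, $u_j\wto u$ in $L^2H_0^1$, and $\rho_j^\gamma$,
$\rho_j|u_j|^2$ and $p_j(\rho_j)$ are bounded in $L^\infty L^1$. The equations
and the Arzel\`a--Ascoli theorem give
\[
\rho_j\to\rho\ \mbox{ in }C_wL^\gamma,\qquad
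J_j:=\rho_ju_j\to J\ \mbox{ in }C_wL^{2\gamma/(\gamma+1)},
\]
with $\rho(0)=\rho_0$ and $J(0)=J_0$. A bar will denote a weak limit in
$L^1_{loc}(Q)$. Let $\nu=\nu_{t,x}$ be the Young measure of the sequence
$\rho_j$.

Theorem \ref{tail1}, with $q=1$, gives
$\int_{K\cap\{\rho_j>R\}}p_j(\rho_j)\le C(K)R^{-1/4}$. Hence $p(\rho_j)$ is
locally equi-integrable, and
\begin{equation}\label{plim}
p(\rho_j)\wto\ov p=\int p\,d\nu,\qquad\delta_j\rho_j^\Gamma\to0
\qquad\mbox{in }L^1_{loc}(Q).
\end{equation}

Let $\chi\in C_c^\infty(Q)$. Both $\chi\rho_j$ and $\chi J_j$ have the form
$\sqrt{\rho_j}\,w_j$, with $w_j$ bounded in $L^\infty L^2$. Split them according
to whether $\rho_j\le R$ or $\rho_j>R$. The first part is bounded in
$L^\infty L^2$. For large $R$ the second is uniformly small in $L^2L^{6/5}$, by
\eqref{hyp} and Lemma \ref{orlicz}. So \eqref{split} holds, and Lemma
\ref{product} gives
\begin{equation}\label{conv}
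J=\rho u,\qquad\rho_ju_j\otimes u_j\to\rho u\otimes u\quad\mbox{in }\mD'(Q).
\end{equation}
Thus $(\rho,u)$ satisfies \eqref{NS} with $\pi=\ov p$ and $S=S(u)$, and the
continuity equation holds in $\mD'((0,T)\times\bR^3)$. The energy is a convex
lower semicontinuous function of density and momentum, so \eqref{energy} passes
to the limit. By convexity again, $\rho^{3/2}\in L\log^kL(K)$ for each compact
$K\subset Q$. It remains to prove \eqref{ren}, and that $\nu$ is a Dirac mass.

\subsection{The effective viscous flux}

Let $b_1$ be a smooth concave function with $b_1(s)=s$ for $s\le1$ and
$b_1(s)=2$ for $s\ge3$. For $l\in\mathbb N$ set $b_l(s)=l\,b_1(s/l)$. By
\eqref{ren}, $b_l(\rho_j)\to\ov{b_l}$ in $C_wL^s$ for all $1<s<\infty$. Lemma
\ref{product} then gives
\begin{equation}\label{bl}
\partial_t\ov{b_l}+\dv(\ov{b_l}\,u)=g_l\quad\mbox{in }\mD'((0,T)\times\bR^3),
\end{equation}
where $g_l$ is the weak $L^2$ limit of
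$(b_l(\rho_j)-\rho_jb_l'(\rho_j))\dv u_j$.

\begin{Lemma}\label{identity}
Let $u\in L^2H_0^1$, $\rho\ge0$, $\rho|u|^2\in L^\infty L^1$ and
$\pi\in L^1_{loc}(Q)$. Suppose $\rho^{3/2}$ is locally in $L\log^kL$ for some
$k>3$, and that \eqref{NS} holds with $S=S(u)$. Let $\beta\in L^\infty(Q)$
satisfy $\partial_t\beta+\dv(\beta u)=g_*\in L^2(Q)$. For
$\chi\in C_c^\infty(Q)$ set
\begin{align*}
B&=\chi\beta,\qquad W=\chi\rho u,\qquad G=B\,\mR W-(\mR B)W,\\
g&=\chi g_*+\beta(\partial_t\chi+u\cdot\nabla\chi),\\
h&=\rho u\,\partial_t\chi+(\rho u\otimes u+\pi I-S(u))\nabla\chi,\\
Z&=(2\mu+\lambda)\,u\cdot\nabla\chi-\mR:(S(\chi u)-\chi S(u)).
\end{align*}
Then
\begin{equation}\label{id}
\int_Q\chi^2\big(\pi-(2\mu+\lambda)\dv u\big)\beta
=\int_Q\big(u\cdot G+BZ-W\cdot\nabla\Delta^{-1}g-h\cdot\nabla\Delta^{-1}B\big).
\end{equation}
\end{Lemma}

See the Appendix for the proof. We apply the lemma to $(\rho_j,u_j)$ with
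$\pi=p_j(\rho_j)$ and $\beta=b_l(\rho_j)$, and to $(\rho,u)$ with $\pi=\ov p$
and $\beta=\ov{b_l}$. We check that each term on the right of \eqref{id}
converges to its counterpart as $j\to\infty$.

By Lemma \ref{known} part A, there is an $r>1$ such that $G_j$ is bounded in
$L^\infty L^r$ and $G_j(t)\wto G(t)$ for almost every $t$. Split
$W_j=W_j'+W_j''$ according to whether $\rho_j\le R$ or $\rho_j>R$, and split
$G_j$ correspondingly. Since $W_j'$ is bounded in $L^\infty L^2$ and $\mR B_j$
in $L^\infty L^6$, the part $G_j'$ is bounded in $L^\infty L^{3/2}$. By Lemma
\ref{orlicz},
\[
\|G_j''\|_{L^2L^{6/5}}\le C\big\|(1+|\mR B_j|)W_j''\big\|_{L^2L^{6/5}}
\le C(\log R)^{1-k/3}.
\]
Here $C$ depends on $l$ and $\chi$, but not on $j$ or $R$. So
$\int u_j\cdot G_j\to\int u\cdot G$ by Lemma \ref{product}.

The sequences $Z_j$ and $\nabla\Delta^{-1}g_j$ converge weakly in
$L^2H^1(\bR^3)$, to $Z$ and $\nabla\Delta^{-1}g$. Thus Lemma \ref{product} also
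handles the second and third terms.

Finally, $\nabla\Delta^{-1}$ is compact from $L^4(\Omega)$ to $C(\ov\Omega)$. So
$\nabla\Delta^{-1}B_j$ converges uniformly on $\ov Q$ to the continuous function
$\nabla\Delta^{-1}B$. The $h_j$ are bounded in $L^1$ and have a common compact
support, and $h_j\to h$ in $\mD'(Q)$ by \eqref{plim} and \eqref{conv}. So the
fourth term converges.

Hence the left sides of \eqref{id} converge too. As $\chi$ is arbitrary,
\eqref{plim} gives
\begin{equation}\label{flux}
D_l:=\ov{p\,b_l}-\ov p\;\ov{b_l}
=(2\mu+\lambda)\big(\ov{b_l\dv u}-\ov{b_l}\,\dv u\big)\quad\mbox{a.e. in }Q.
\end{equation}

\subsection{Strong convergence of the density}

\noindent{\bf Step 1: the size of the oscillations.}
In terms of the Young measure,
\[
D_l=\frac12\iint(p(s)-p(s'))(b_l(s)-b_l(s'))\,d\nu(s)\,d\nu(s')\ge0 .
\]
Since $p(s)/s$ is increasing,
$|p(s)-p(s')|\ge p(|s-s'|)\ge p(|b_l(s)-b_l(s')|)$. Therefore
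\[
\Theta_l:=\int_Q\iint|b_l(s)-b_l(s')|^{\gamma+1}\,d\nu\,d\nu\le C+C\int_QD_l .
\]
On the other hand, by \eqref{flux} and the inequalities of H\"older and Jensen,
\[
\int_QD_l=(2\mu+\lambda)\lim_j\int_Q(b_l(\rho_j)-\ov{b_l})\dv u_j
\le C\Theta_l^{1/(\gamma+1)} .
\]
So $\Theta_l\le C$, uniformly in $l$. Jensen's inequality and Fatou's lemma now
give
\begin{equation}\label{osc}
\lim_j\int_Q|b_l(\rho_j)-\ov{b_l}|^{\gamma+1}\le C,\qquad
\int_Q\int|s-\rho|^{\gamma+1}\,d\nu(s)\le C .
\end{equation}

\noindent{\bf Step 2: the limit is renormalized.}
The continuity equation is already known, so we may assume in \eqref{ren} that
$b'=0$ on some interval $[M,\infty)$. By \eqref{bl} and Lemma \ref{known} part
B, the function $\ov{b_l}$ satisfies \eqref{ren} with right side
$b'(\ov{b_l})g_l$. Let $l\ge2M$ and $F=\{\ov{b_l}\le M\}\cap Q$. We have
$0\le b_l(s)-sb_l'(s)\le b_l(s)\one_{\{s\ge l\}}$, and
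\[
l\le b_l(\rho_j)\le2|b_l(\rho_j)-\ov{b_l}|\qquad\mbox{on }F\cap\{\rho_j\ge l\}.
\]
By \eqref{osc},
\[
\|b'(\ov{b_l})g_l\|_{L^1(Q)}
\le C\limsup_j\|b_l(\rho_j)\one_{\{\rho_j\ge l\}}\|_{L^2(F)}
\le Cl^{(1-\gamma)/2}.
\]
Since $\ov{b_l}\to\rho$ in $L^1(Q)$, letting $l\to\infty$ proves \eqref{ren} for
$(\rho,u)$.

\medskip\noindent{\bf Step 3: conclusion.}
Let $L_l(s)=s\int_1^sb_l(y)y^{-2}dy$. This function is affine for large $s$, and
$sL_l'-L_l=b_l$. Also $|L_l(s)|\le s|\log s|$, and $L_l(s)=s\log s$ for
$s\le l$. Equation \eqref{ren} holds for $b=L_l$, as one sees by using
$L_l(\cdot+\kappa)$ and letting $\kappa\to0$. We integrate it for $\rho_j$ and
for $\rho$. By Lemma \ref{known} part B the initial values are attained in
$L^1$, and $\rho_j(0)\to\rho_0$ in $L^1$. Subtracting and letting $j\to\infty$,
\[
\int_Q\big(\ov{L_l}-L_l(\rho)\big)
=\int_Q(T-t)\big(b_l(\rho)\dv u-\ov{b_l\dv u}\big)
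\le\int_Q(T-t)\big(b_l(\rho)-\ov{b_l}\big)\dv u .
\]
The inequality comes from \eqref{flux} and $D_l\ge0$. As $l\to\infty$, the
function $b_l(\rho)-\ov{b_l}$ tends to zero almost everywhere. It is dominated
by $\int|s-\rho|\,d\nu$, which is in $L^2(Q)$ by \eqref{osc}. We conclude that
\[
\int_Q\Big(\int s\log s\,d\nu(s)-\rho\log\rho\Big)\le0 .
\]
By strict convexity, $\nu$ is the Dirac mass at $\rho$ almost everywhere. Hence
$\rho_j\to\rho$ in $L^1(Q)$ and $\ov p=p(\rho)$. This completes the proof of
Theorem \ref{compact}. \qed

It is useful to compare these estimates with those of \cite{L} and \cite{FNP}.
There the test function is essentially $\nabla\Delta^{-1}\rho^\theta$, and the
convective term is estimated in absolute value. This bounds
$\rho^{\gamma+\theta}$ with $\theta=2\gamma/3-1$, which is no gain when
$\gamma\le3/2$. In \eqref{virial} the main part of the convective term has a
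favorable sign. Theorem \ref{tail1} with $q=1$ gives every $\theta<1/4$,
locally, for all $\gamma$. That case has $\tau=1$, needs no iteration, and
already gives existence for $\gamma>5/4$. The iteration of Section 4 lowers this
to $27/22$. For the powers $\gamma>27/22$, H\"older's inequality could replace
Lemma \ref{orlicz}; the Orlicz form reaches the borderline laws in \eqref{G}.

For smaller $\gamma$ the pressure still cannot concentrate in the interior of
$Q$, and \eqref{hyp} is the only estimate missing. We do not know whether
Serre's inviscid exponent $1/3$ holds for viscous flows. If it did, Theorem
\ref{compact} would give existence for $\gamma>7/6$.

\section{Appendix}

\subsection{Proof of Lemma \ref{product}}

Let a superscript $\sigma$ denote convolution in $x$ with an even mollifier at
scale $\sigma$. For fixed $\sigma$, the functions $h_j^\sigma$ are uniformly
bounded, have a common bounded support, and converge to $h^\sigma$ almost
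everywhere. So they converge in $L^2$, and
\[
\int h_jv_j^\sigma=\int h_j^\sigma v_j\to\int h^\sigma v=\int hv^\sigma .
\]
The differences $v_j-v_j^\sigma$ are bounded in $L^2L^6$ and are $O(\sigma)$ in
$L^2L^2$. Hence they are $O(\sigma^{1/2})$ in $L^2L^3$. By \eqref{split},
\[
\sup_j\Big|\int h_j(v_j-v_j^\sigma)\Big|\le C(\kappa)\sigma^{1/2}+C\kappa .
\]
Also $h\in L^2L^{6/5}$, by \eqref{split} and Fatou's lemma, and $v^\sigma\to v$
in $L^2L^6$. Now let $j\to\infty$, then $\sigma\to0$, then $\kappa\to0$. \qed

\subsection{Proof of Lemma \ref{identity}}

In $\mD'(\bR^4)$ we have
\[
\partial_tB+\dv(Bu)=g,\qquad
\partial_tW+\dv\big(W\otimes u+\chi\pi I-\chi S(u)\big)=h,
\]
and every term has compact support in $Q$. This time let $\sigma$ denote
mollification in $(t,x)$. The function $\Phi^\sigma=\nabla\Delta^{-1}B^\sigma$
is smooth, and
\[
\nabla\Phi^\sigma=\mR B^\sigma,\qquad\dv\Phi^\sigma=B^\sigma,\qquad
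\partial_t\Phi^\sigma=\nabla\Delta^{-1}g^\sigma-\mR(Bu)^\sigma .
\]
Testing the equation for $W$ with $\Phi^\sigma$ gives
\[
\int\chi\big(\pi B^\sigma-S(u):\mR B^\sigma\big)
=\int\big(W\cdot\mR(Bu)^\sigma-(W\otimes u):\mR B^\sigma
-W\cdot\nabla\Delta^{-1}g^\sigma-h\cdot\Phi^\sigma\big).
\]
Let $\sigma\to0$. The terms with $\pi$ and $h$ converge by dominated
convergence, and the term with $S(u)$ converges because $B^\sigma\to B$ in
$L^2$. The first and third terms on the right converge because
$W\in L^2L^{6/5}$ and the other factors converge in $L^2L^6$. For the second
term on the right, Lemma \ref{orlicz} gives
\[
\big\||W|\,|\mR(B^\sigma-B)|\big\|_{L^2L^{6/5}}
\le CR^{1/2}\|B^\sigma-B\|_{L^2L^3}+C(\log R)^{1-k/3}
\]
for every $R\ge e$. So this norm tends to zero, which suffices since
$u\in L^2L^6$. The identity therefore holds without the mollifiers.

As $\mR$ is self-adjoint, the first two terms on the right add up to
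$\int u\cdot G$. Since $\mR:S(\chi u)=(2\mu+\lambda)\dv(\chi u)$,
\[
\int\chi S(u):\mR B=\int B\,\mR:(\chi S(u))
=\int B\big((2\mu+\lambda)\chi\dv u+Z\big).
\]
This proves \eqref{id}. \qed

\end{document}
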